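\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\na}{\nabla}
\newcommand{\Ga}{\Gamma}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Regularity of All Finite Energy Weak Solutions to the
Two-Dimensional Compressible Navier-Stokes Equations
with a Stiff Singular Pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the barotropic compressible Navier-Stokes equations on the
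two-dimensional torus, with arbitrary constant viscosities and a pressure that
blows up at a doubly exponential rate at a maximal density. We prove that every
finite energy weak solution is regular for all positive times: the pressure is
bounded, the velocity is bounded in $H^1$, the effective viscous flux and the
vorticity are locally in $L^2_tH^1_x$, and the energy equality holds. The bounds
depend on the solution only through its mass and energy, and they are uniform
away from the initial time. Vacuum is allowed. We assume no smallness, no
symmetry, no large viscosity and no regularity of the initial data. Such
solutions exist for all data of finite energy. The main step shows that energy
cannot cascade to small scales. It uses a frequency cut-off weighted by the
density and a pigeonhole argument over shrinking time intervals.

\medskip
\noindent\textbf{Keywords:} Compressible Navier-Stokes equations; Weak solutions;
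Regularity; Singular pressure; Large initial data; Vacuum
\end{abstract}

\section{Introduction and main results}

A viscous barotropic fluid on $\T^2=\mathbb R^2/\mathbb Z^2$, with density $\rho$
and velocity $u=(u^1,u^2)$, obeys
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\na P(\rho)=Lu,\qquad
Lu:=\mu\Delta u+(\mu+\lambda)\na\dv u .
\end{cases}
\end{equation}
The viscosity coefficients are constants, and we only ask that
\begin{equation}\label{visc}
\mu>0,\qquad \nu:=2\mu+\lambda>0 .
\end{equation}
The pressure is singular at a maximal density, which we normalize to be $1$. More
precisely, $P\in C^1([0,1))\cap C^\infty((0,1))$, $P(0)=0$ and $P>0$ on $(0,1)$.
We call $\Ga(\rho):=\rho P'(\rho)/P(\rho)$ the local adiabatic exponent, and we
assume that
\begin{gather}
\Ga\ \text{is nondecreasing},\qquad \inf\Ga>1,\qquad
\lim_{\rho\to1}\Ga(\rho)=\infty, \label{P1}\\
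\rho\,(\log\Ga)'\le(\log\Ga)^{6/5}\qquad\text{for $\rho$ close to }1. \label{P2}
\end{gather}
A typical example is
\begin{equation}\label{ex}
P(\rho)=\rho^\gamma\exp\big(\exp\big((1-\rho)^{-k}\big)\big),\qquad
\gamma>1,\quad k>5 .
\end{equation}

For incompressible flows in two dimensions, every finite energy weak solution is
regular for positive times \cite{La}. The compressible theory is far less
complete. Weak solutions with large data were constructed by Lions \cite{L2} and
by Feireisl-Novotn\'y-Petzeltov\'a \cite{FNP} for $P=a\rho^\gamma$. For singular
pressures, which model hard spheres and congestion, they were constructed by
Feireisl-Zhang \cite{FZ} and Perrin-Zatorska \cite{PZ}. The regularity of these
solutions is a long-standing question. Desjardins \cite{De} built more regular
solutions from bounded densities and $H^1$ velocities, and showed in two
dimensions that they persist while the density stays bounded; see also
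\cite{SZ}. Such solutions, and smoother ones, are global under smallness
conditions \cite{MN,H,HLX,XZ}. In three dimensions smooth solutions can implode
\cite{MRRS}.

For large two-dimensional data, the usual way to global bounds is a strong bulk
viscosity. Vaigant-Kazhikhov \cite{VK} took $\lambda=\rho^\beta$ with $\beta>3$.
The range was enlarged to $\beta>4/3$ in \cite{HL}, and recently to $\beta>1$ in
\cite{FJLL} and to $\beta=1$ in \cite{FHL,LLY}. For constant viscosities,
Danchin-Mucha \cite{DM} obtained global solutions with bounded density when $\nu$
is large and $\nu^{1/2}\|\dv u_0\|_{L^2}$ is bounded. Lei-Xiong \cite{LX} removed
the second condition. Uniqueness in the class of \cite{DM} is proved in
\cite{PV}. These works construct one regular solution from regular data. An
arbitrary weak solution can then be reached through a weak-strong uniqueness
principle, as in \cite{FLN,U1}, and this again requires regular data.

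The present paper starts from the question left by \cite{DM,LX}: what can be said
when $\nu$ is not large and only the energy is finite? For the pressures
\eqref{P1}--\eqref{P2} we prove that all weak solutions become regular
immediately. We know of no earlier result of this kind for \eqref{ns} in more
than one dimension.

We fix some notation. Integrals without a domain are over $\T^2$, and
$\|\cdot\|_q$ is the norm of $L^q(\T^2)$. With $\na^\bot=(-\partial_2,\partial_1)$,
the vorticity and the effective viscous flux are
\[
\omega:=\curl u=\na^\bot\cdot u,\qquad G:=\nu\dv u-P,
\qquad\text{so that}\qquad Lu-\na P=\na G+\mu\na^\bot\omega .
\]
We also set
\[
a(v,w):=\int\big(\nu\dv v\dv w+\mu\curl v\curl w\big)dx,\qquad
\Phi(\rho):=\rho\int_0^\rho\frac{P(s)}{s^2}\,ds .
\]
Thus $a(v,w)=-\int Lv\cdot w\,dx$, and $a(v,v)$ is comparable to $\|\na v\|_2^2$.
The energy is
\[
E(t):=\int\Big(\frac12\rho|u|^2+\Phi(\rho)\Big)dx .
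\]

\begin{definition}\label{def}
Let $0<T^*\le\infty$, $M>0$ and $E_0\ge1$. We call $(\rho,u)$ a finite energy weak
solution on $(0,T^*)$, with mass $M$ and energy at most $E_0$, if
\[
0\le\rho<1\ \text{a.e.},\qquad \int\rho\,dx=M,\qquad
u\in L^2_{\rm loc}(0,T^*;H^1),\qquad P(\rho)\in L^1_{\rm loc}(0,T^*;L^1),
\]
if \eqref{ns} holds in the sense of distributions, and if
\begin{equation}\label{ei}
E(t)\le E_0\ \text{ for a.e. }t,\qquad
\frac{dE}{dt}+a(u,u)\le0\ \text{ in }\mathcal D'(0,T^*).
\end{equation}
\end{definition}

Our main result is the following.

\begin{theorem}\label{th1}
Assume \eqref{visc}--\eqref{P2}. For each $\tau>0$ there is a constant $C$,
depending only on $\tau,M,E_0,\mu,\lambda$ and $P$, such that every finite energy
weak solution on $(0,T^*)$ with mass $M$ and energy at most $E_0$ satisfies, for
a.e. $t\in(\tau,T^*)$,
\begin{equation}\label{reg}
\|P(\rho(t))\|_\infty+\|u(t)\|_{H^1}
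+\int_t^{\min\{t+1,T^*\}}\big(\|\na G\|_2^2+\|\na\omega\|_2^2+\|\na u\|_4^4\big)ds
\le C .
\end{equation}
Moreover, the energy equality $dE/dt+a(u,u)=0$ holds in $\mathcal D'(0,T^*)$.
\end{theorem}

The second theorem shows that this class contains a solution for every datum of
finite energy.

\begin{theorem}\label{th2}
Assume \eqref{visc}--\eqref{P2}. Let $0\le\rho_0<1$ and $\int\rho_0\,dx>0$. Let
$m_0$ vanish where $\rho_0=0$, and let $|m_0|^2/\rho_0+\Phi(\rho_0)\in L^1$. Then
there is a finite energy weak solution on $(0,\infty)$ such that
$(\rho,\rho u)(t)\to(\rho_0,m_0)$ in $\mathcal D'(\T^2)$ as $t\to0$. It satisfies
\eqref{reg}. If $(\rho_0,m_0)$ is smooth and takes values in
$(0,1)\times\mathbb R^2$, the solution can be taken smooth on
$\T^2\times[0,\infty)$.
\end{theorem}

\begin{remark}
The bounds \eqref{reg} are the basic ones of the class of Desjardins \cite{De} and
Danchin-Mucha \cite{DM}. One cannot expect the density itself to become
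continuous, because its jumps are carried by the flow \cite{H}.
\end{remark}

\begin{remark}
Condition \eqref{P2} concerns only densities close to the maximal one, and the
value of the maximal density is irrelevant. An admissible pressure may therefore
coincide with $a\rho^\gamma$, for any $\gamma>1$, up to any prescribed density.
\end{remark}

\begin{remark}
Conditions \eqref{P1}--\eqref{P2} force a singularity that is at least doubly
exponential. Our proof does not cover $P=a\rho^\gamma$, nor the singularities
$(1-\rho)^{-\beta}$. We make no claim about uniqueness for data of finite energy.
\end{remark}

Let us describe the proof. The bound $\rho<1$ does not give regularity, because
$P$ may be unbounded. The energy is invariant under parabolic scaling, but it
controls only $P/\Ga$. Sound waves of length $r$ oscillate about $\Ga$ times
during the viscous time $r^2$. Viscosity alone thus removes a fraction of order
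$1/\Ga$ of their energy each time the pressure doubles, and these fractions have
a finite sum, since $\int d(\log P)/\Ga=\int d\rho/\rho$. We improve the fraction
by a power of $\log\Ga$. By \eqref{P2} this makes the sum diverge.

The gain comes from looking backward from a fixed time $T$. On most time scales,
little energy is dissipated just before $T$. On most pressure levels, little
potential energy is left at time $T$. Choose a scale and a matching level with
both properties. A particle that was recently above this level must have lost a
factor $\Ga^{c}$ in pressure by time $T$, and so it has paid for a large
expansion. Hence such particles are few. The momentum equation shows that a small
set cannot carry a large pressure impulse, so almost no energy crosses the chosen
scale (Lemma \ref{step}). To speak of the kinetic energy below a given scale in
the presence of vacuum, we use Peetre's $K$-functional \cite{BL} between
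$L^2(\rho\,dx)$ and $H^1$. Its time derivative can be computed for weak solutions.

Once the energy at small scales decays, we prove in turn that $P\in L^q$ for all
finite $q$, that $u\in H^1$, and that $P\in L^\infty$. Here we rely on known
devices: the effective viscous flux \cite{H,L2}, the transport equation for
$\nu\log\rho+\Delta^{-1}\dv(\rho u)$ \cite{L2,VK,De}, which we localize in space,
and the effective velocity of Haspot \cite{Ha}. The pressure impulse is estimated
by a localized form of the pressure estimate of Lions \cite{L2}.

Section 2 collects the tools. Section 3 proves the decay of the energy at small
scales, and Section 4 derives from it the bounds on the pressure and the velocity.
The theorems are proved in Section 5.

\section{Preliminaries}

In Sections 2--4, $(\rho,u)$ is a finite energy weak solution. Constants, including
those hidden in $\lesssim$, depend only on $M,E_0,\mu,\lambda$ and $P$ unless
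stated otherwise. From \eqref{ei} we have
\begin{equation}\label{basic}
\|\rho u(t)\|_2\lesssim1,\qquad E(t)+\int_0^ta(u,u)\,ds\le E_0
\qquad\text{for a.e. }t .
\end{equation}
For $0<r\le1/4$ we put $\chi_r(y):=|y|^{-1}1_{\{|y|<r\}}$. We begin with some
standard inequalities.

\begin{lemma}\label{ineq}
Let $v\in H^1$, let $\bar v$ be its mean, and let $4\le q<\infty$. With constants
independent of $q$ and $r$,
\begin{gather}
\|v-\bar v\|_q\lesssim\sqrt q\,\|v-\bar v\|_2^{2/q}\|\na v\|_2^{1-2/q},\qquad
\|v\|_{H^1}\lesssim\|\sqrt\rho\,v\|_2+\|\na v\|_2, \label{gn}\\
\|\chi_r*g\|_q\lesssim\sqrt q\,r^{2/q}\|g\|_2,\qquad
\|\chi_r*f\|_\infty\lesssim\|f\|_1^{1/2}\quad\text{if }0\le f\le1. \label{young}
\end{gather}
The maximal function $v^\#$ of $|\na v|$ satisfies $\|v^\#\|_2\lesssim\|\na v\|_2$
and, for a.e. $x,y$,
\begin{equation}\label{haj}
|v(x)-v(y)|\lesssim|x-y|\big(v^\#(x)+v^\#(y)\big).
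\end{equation}
\end{lemma}

The inequalities \eqref{gn} are those of Gagliardo-Nirenberg and Poincar\'e, and
\eqref{haj} can be found in \cite{Hj}. The first bound in \eqref{young} is Young's
inequality. The second follows by splitting the integral at $|y|=\|f\|_1^{1/2}$.

We write $D\zeta:=\zeta_t+\dv(\zeta u)-\zeta\dv u$ for the material derivative.
The next lemma follows from the commutator lemma of DiPerna-Lions \cite{DL}.

\begin{lemma}\label{chain}
Suppose that, locally in time, $\zeta=(\zeta_1,\zeta_2)\in L^\infty_tL^2_x$ and
$D\zeta\in L^1_{t,x}$. Then $D\big(B(\zeta)\big)=\na B(\zeta)\cdot D\zeta$ for every
$B\in C^1(\mathbb R^2)$ with bounded gradient. In particular
$\rho\in C((0,T^*);L^q)$ for $q<\infty$, and for $b\in C^1([0,1])$,
\begin{equation}\label{ren}
b(\rho)_t+\dv\big(b(\rho)u\big)=\big(b(\rho)-\rho b'(\rho)\big)\dv u .
\end{equation}
\end{lemma}

We turn to the pressure. Write $\Ga[p]:=\Ga(P^{-1}(p))$. For $c>0$ the potential
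energy above the pressure level $c$ is
\[
\Phi_c(\rho):=\rho\int_0^\rho\frac{(P(s)-c)_+}{s^2}\,ds .
\]
It is nondecreasing in $\rho$ and nonincreasing in $c$.

\begin{lemma}\label{press}
We have
\begin{equation}\label{phi}
P\le\Ga\Phi,\qquad \Phi_c\le\frac{(P-c)_+}{\Ga[c]-1},\qquad
P\le8\Ga\Phi_c\ \text{ where }P\ge4c .
\end{equation}
Let $h$ be large, and let $R_0<R$ satisfy
\begin{equation}\label{block}
\log\Ga(R_0)=h/2,\qquad \log\Ga(R)=h .
\end{equation}
Then
\begin{equation}\label{slow}
\log\frac R{R_0}\ge\frac12h^{-1/5},\qquad
\Ga[e^hp]\le2\Ga[p]\quad\text{for }P(R_0)\le p\le e^{-h}P(R).
\end{equation}
Finally, $P$ and $\Phi$ tend to infinity as $\rho\to1$, and for all large $p$,
\begin{equation}\label{log}
\Ga[p]^{1/3}\le\log p\le\Ga[p].
\end{equation}
\end{lemma}

\begin{proof}
The function $s^{-\Ga(\rho)}P(s)$ is nonincreasing on $(0,\rho]$, and the function
$s^{-\Ga[c]}(P(s)-c)_+$ is nondecreasing. This gives the first two inequalities in
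\eqref{phi}. For the third, let $P(\rho')=P(\rho)/2$. Then
$\log(\rho/\rho')\ge\log2/\Ga(\rho)$, and $P(s)-c\ge P(\rho)/4$ on $[\rho',\rho]$.

On $[R_0,R]$, condition \eqref{P2} gives
\[
\frac{d\log\Ga}{d\log\rho}\le h^{6/5},\qquad
\frac{d\log\Ga}{d\log P}\le h^{6/5}e^{-h/2},
\]
and \eqref{slow} follows. Hence
$\log P(R)-\log P(R_0)\ge\frac12e^{h/2}h^{-1/5}$. This shows that $P$ is unbounded
and proves the lower bound in \eqref{log}. Then $\Phi\ge P/\Ga\to\infty$. The upper
bound in \eqref{log} follows from $\log P(R)\le\log P(1/2)+\Ga(R)\log2$.
\end{proof}

Fix a smooth radial function $\varphi\ge0$, supported in the unit ball, with
integral one. For $0<r\le1/4$ set
\[
\varphi_r(y):=r^{-2}\varphi(y/r),\qquad
\Psi_r(y):=\frac{y}{2\pi|y|^2}\int_{|y'|>|y|}\varphi_r(y')\,dy' .
\]
Then $\dv\Psi_r=\delta_0-\varphi_r$, $\curl\Psi_r=0$ and $|\Psi_r|\le\chi_r$. Also
$|\na\Psi_r(y)|\lesssim|y|^{-1}\chi_r(y)$ for $y\ne0$. With
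$\Psi_r*X:=\sum_i\Psi_r^i*X^i$, every periodic distribution $g$ satisfies
\begin{equation}\label{kernel}
\Psi_r*\na g=g-\varphi_r*g,\qquad \Psi_r*\na^\bot g=0 .
\end{equation}

\begin{lemma}\label{xi}
The function $\xi_r:=\Psi_r*(\rho u)$ satisfies
\begin{equation}\label{Dxi}
D\xi_r=G-\varphi_r*G+F_r,
\end{equation}
where, uniformly in $r$ and in $4\le q<\infty$,
\begin{gather}
|F_r|\lesssim u^\#\,\big(\chi_r*|\rho u|\big)+\chi_r*\big(u^\#|\rho u|\big),
\label{F1}\\
\|F_r\|_q\lesssim q^2\big(1+\|\na u\|_2^2\big),\qquad
\|F_r\|_\infty\lesssim\|\na u\|_4\|u\|_8 . \label{F2}
\end{gather}
\end{lemma}

\begin{proof}
Convolve the momentum equation with $\Psi_r$, use \eqref{kernel}, and add
$u\cdot\na\xi_r$ to both sides. This gives \eqref{Dxi} with
\[
F_r(x)=\sum_{i,j}\int\partial_j\Psi_r^i(x-y)\big(u^j(x)-u^j(y)\big)(\rho u^i)(y)\,dy .
\]
Now \eqref{F1} follows from \eqref{haj}. By \eqref{gn},
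\[
\|u-u(\cdot-y)\|_{2q}\lesssim\sqrt q\,|y|^{1/q}\|\na u\|_2,\qquad
\|u\|_{2q}\lesssim\sqrt q\,(1+\|\na u\|_2).
\]
Since $\int_{|y|<r}|y|^{1/q-2}dy\lesssim q$, Minkowski's inequality gives the first
bound in \eqref{F2}. The second follows from
$|u(x)-u(y)|\lesssim|x-y|^{1/2}\|\na u\|_4$ and H\"older's inequality.
\end{proof}

Finally we introduce the kinetic energy below the scale $r$. At a fixed time, for
a vector field $W$ with $\sqrt\rho\,W\in L^2$, define
\begin{equation}\label{K}
K_r[W]:=\min_{V\in H^1}
\Big(\frac12\int\rho|W-V|^2dx+\frac{r^2}2a(V,V)\Big),\qquad K_r:=K_r[u].
\end{equation}
By \eqref{gn} there is a unique minimizer $V_r$. It belongs to $H^2$ and solves
\begin{equation}\label{EL}
r^2LV_r=\rho(V_r-W).
\end{equation}
The definition shows that $K_r[W]\le\frac12\|\sqrt\rho\,W\|_2^2$ and that
$K_r[W]\le K_{r'}[W]\le(r'/r)^2K_r[W]$ for $r\le r'$.

\begin{lemma}\label{Klem}
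Let $0<r\le1/4$ and $W\in H^1$. Then
\begin{gather}
r\|\na V_r\|_2+r^2\|\na^2V_r\|_2\lesssim K_r[W]^{1/2}, \label{K1}\\
a(V_r,V_r)\le a(W,V_r)=2r^{-2}K_r[W]\le a(W,W). \label{K2}
\end{gather}
The quantity $\cR_r:=-r^2\int LV_r\cdot(u\cdot\na V_r)\,dx$ satisfies
\begin{equation}\label{K3}
|\cR_r|\lesssim r^2\|\na u\|_2\|\na V_r\|_2\|\na^2V_r\|_2 .
\end{equation}
The combination $w:=2V_{\sqrt2r}-V_r$ satisfies
\begin{equation}\label{K4}
Lw=r^{-2}\rho\,(V_{\sqrt2r}-V_r),\qquad
\|\dv w\|_\infty\lesssim r^{-2}K_r[W]^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{K1} follows from \eqref{K}, \eqref{EL} and $\rho\le1$. Testing
\eqref{EL} with $V_r$ and with $W$ gives
$2K_r[W]=\int\rho(W-V_r)\cdot W\,dx=r^2a(W,V_r)$. The two inequalities in
\eqref{K2} come from \eqref{K}, the second by taking $V=W$.

Next, $\cR_r=r^2a(V_r,u\cdot\na V_r)$ for smooth fields. The terms with second
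derivatives are $u\cdot\na(\dv V_r)^2$ and $u\cdot\na(\curl V_r)^2$. Integrating
them by parts gives $|\cR_r|\lesssim r^2\int|\na u||\na V_r|^2dx$. By \eqref{gn}
and density we obtain \eqref{K3}.

The identity in \eqref{K4} follows from \eqref{EL}. Put $\zeta=V_{\sqrt2r}-V_r$ and
$K=K_r[W]$, so that $\|\sqrt\rho\,\zeta\|_2+r\|\na\zeta\|_2\lesssim K^{1/2}$. Let
$B$ be the ball with center $x$ and radius $r$. By \eqref{kernel},
$\nu\dv w=\nu\varphi_r*\dv w+\Psi_r*Lw$, so
\[
|\dv w(x)|\lesssim r^{-1}\|\na w\|_2+r^{-2}\int_B\frac{\rho|\zeta|}{|x-y|}\,dy .
\]
The first term is $O(r^{-2}K^{1/2})$. Let $\zeta_B$ be the mean of $\zeta$ over $B$.
The Sobolev-Poincar\'e inequality on $B$ and \eqref{young} give
\begin{gather*}
\int_B\frac{|\zeta-\zeta_B|}{|x-y|}\,dy
\lesssim r^{1/2}\|\zeta-\zeta_B\|_{L^4(B)}\lesssim r\|\na\zeta\|_2,\\
|\zeta_B|\int_B\frac{\rho\,dy}{|x-y|}
\lesssim\|\sqrt\rho\,\zeta_B\|_{L^2(B)}
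\lesssim\|\sqrt\rho\,\zeta\|_2+r\|\na\zeta\|_2 .
\end{gather*}
Both are $O(K^{1/2})$, which proves \eqref{K4}.
\end{proof}

\section{A Priori Estimates I: Decay of the Energy at Small Scales}

Differential identities and inequalities in time are understood in the sense of
distributions. We first compute the evolution of the kinetic energy above the
scale $r$,
\[
\Lambda_r[W]:=\frac12\int\rho|W|^2dx-K_r[W]
=\max_{V\in H^1}\Big(\int\rho W\cdot V\,dx-\frac12\int\rho|V|^2dx
-\frac{r^2}2a(V,V)\Big).
\]
It depends only on $\rho$ and $\rho W$, and the maximum is attained at $V_r$.

\begin{lemma}\label{low}
{\rm(i)} Suppose that, on some time interval, $W\in L^2_tH^1_x$,
$\sqrt\rho\,W\in L^\infty_tL^2_x$, $g\in L^2_{t,x}$ and
\begin{equation}\label{Weq}
(\rho W)_t+\dv(\rho u\otimes W)=LW+\rho g .
\end{equation}
Then
\begin{equation}\label{low1}
\frac d{dt}\Lambda_r[W]=-a(W,V_r)+\int\rho g\cdot V_r\,dx+\cR_r .
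\end{equation}
{\rm(ii)} For $W=u$, with $w$ as in Lemma \ref{Klem},
\begin{equation}\label{low2}
\frac d{dt}\big(2\Lambda_{\sqrt2r}[u]-\Lambda_r[u]\big)
=-a(u,w)+\int P\dv w\,dx+2\cR_{\sqrt2r}-\cR_r .
\end{equation}
\end{lemma}

\begin{proof}
Let a superscript $\varepsilon$ denote mollification in time. Let
$V_r^\varepsilon$ be the solution of
$\rho^\varepsilon V-r^2LV=(\rho W)^\varepsilon$, and let $\Lambda_r^\varepsilon$ be
the corresponding maximum. Since $0\le\rho^\varepsilon\le1$ and
$\int\rho^\varepsilon dx=M$, these problems are uniformly coercive. Hence
$V_r^\varepsilon$ is $C^1$ in time, it is bounded in $L^\infty_tH^2_x$, and it
converges to $V_r$ in $H^2$ for a.e. $t$. As $V^\varepsilon_r$ is the maximizer,
\[
\frac d{dt}\Lambda_r^\varepsilon
=\int\partial_t(\rho W)^\varepsilon\cdot V_r^\varepsilon\,dx
-\frac12\int\partial_t\rho^\varepsilon\,|V_r^\varepsilon|^2dx .
\]
Insert the mollified equations and let $\varepsilon\to0$. This is allowed because
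$\rho u\otimes W\in L^1_tL^2_x$. The transport terms converge to
$\int\rho(W-V_r)\cdot(u\cdot\na V_r)\,dx$, which equals $\cR_r$ by \eqref{EL}. This
proves (i).

For (ii) we form the combination before inserting the equations. The momentum
equation is then tested with
$w^\varepsilon=2V^\varepsilon_{\sqrt2r}-V^\varepsilon_r$, and
$Lw^\varepsilon=r^{-2}\rho^\varepsilon(V^\varepsilon_{\sqrt2r}-V_r^\varepsilon)$.
So $w^\varepsilon$ is bounded in $L^\infty_tW^{2,4}_x$ and converges to $w$ in
$C^1(\T^2)$ for a.e. $t$. Since $P^\varepsilon\to P$ in $L^1_{\rm loc}$, the
pressure term converges too.
\end{proof}

\begin{lemma}\label{high}
Let $0<r\le1/4$, $c>0$ and $\cF:=2K_{\sqrt2r}-K_r+\int\Phi_c(\rho)\,dx$. Then
$K_r\le2K_{\sqrt2r}-K_r\le3K_r$, and
\begin{equation}\label{Fineq}
\frac{d\cF}{dt}+a(u,u)\le C\Big(\frac{K_r}{r^2}+\frac{K_r}r\|\na u\|_2
+\|\min\{P,c\}\|_2\|\na u\|_2+\frac{K_r^{1/2}}{r^2}\int(P-c)_+dx\Big).
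\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ren} with $b=\Phi-\Phi_c$,
\begin{equation}\label{lowpot}
\frac d{dt}\int(\Phi-\Phi_c)\,dx=-\int\min\{P,c\}\dv u\,dx .
\end{equation}
Subtract \eqref{lowpot} and \eqref{low2} from the energy inequality \eqref{ei}. The
result is
\[
\frac{d\cF}{dt}+a(u,u)\le a(u,w)-2\cR_{\sqrt2r}+\cR_r
+\int\min\{P,c\}\dv(u-w)\,dx-\int(P-c)_+\dv w\,dx .
\]
Now apply \eqref{K1}--\eqref{K4}, noting that $\|\na w\|_2\lesssim\|\na u\|_2$ by
\eqref{K2}.
\end{proof}

The next lemma bounds the pressure impulse on a small set.

\begin{lemma}\label{impulse}
Let $\beta:[0,1]\to[0,1]$ be smooth, with $|\beta-2\rho\beta'|\le\kappa$ for some
$\kappa\ge1$. Let $I\subset(0,T^*)$ be a compact interval, and put
$f:=\beta(\rho)^2$ and $\sigma:=\int_I\|\na u\|_2\,dt$. Then
\begin{equation}\label{betavar}
\big|\|\beta(\rho(t))\|_2-\|\beta(\rho(s))\|_2\big|\lesssim\kappa\sigma
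\qquad(s,t\in I).
\end{equation}
If $\sup_I\int f\,dx\le mr^2$ with $0<m\le1$ and $0<r\le1/4$, then for all $q\ge4$,
\begin{equation}\label{imp}
\int_I\!\int fP\,dxdt\le C\sqrt q\,m^{-1/q}\big(mr^2+\kappa\sigma r\sqrt m\big)
+\int_I\!\int P\,(\varphi_r*f)\,dxdt .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ren}, $f_t+\dv(fu)=k\dv u$ with $|k|\le\kappa\beta$. Thus
$|\frac d{dt}\|\beta\|_2^2|\lesssim\kappa\|\beta\|_2\|\na u\|_2$, which gives
\eqref{betavar}.

Apply Lemma \ref{chain} to the product of $f$ and a truncation of $\xi_r$, and
remove the truncation by dominated convergence. With \eqref{Dxi} we obtain
\begin{align*}
\int fP\,dx={}&\int P\,(\varphi_r*f)\,dx-\frac d{dt}\int f\xi_r\,dx
+\int k\,\xi_r\dv u\,dx\\
&+\nu\int f(\dv u-\varphi_r*\dv u)\,dx+\int fF_r\,dx .
\end{align*}
Let $1/s=1/2-1/q$. Since $0\le\beta\le1$, we have
$\|\beta\|_s\le(r\sqrt m)^{1-2/q}$. By \eqref{young} and \eqref{basic},
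\[
\big\|\beta\,(\chi_r*|\rho u|)\big\|_2\le\|\beta\|_s\big\|\chi_r*|\rho u|\big\|_q
\lesssim\sqrt q\,m^{-1/q}\,r\sqrt m=:A .
\]
As $|\xi_r|\le\chi_r*|\rho u|$, it follows that
\[
\Big|\int f\xi_r\,dx\Big|\lesssim Ar\sqrt m,\qquad
\Big|\int k\,\xi_r\dv u\,dx\Big|\lesssim\kappa A\|\na u\|_2 .
\]
The viscous term is $O(r\sqrt m\,\|\na u\|_2)$. Finally, \eqref{F1} and
\eqref{young} give
\[
\int f|F_r|\,dx\lesssim\|u^\#\|_2\big(A+\|\rho u\|_2\|\chi_r*f\|_\infty\big)
\lesssim A\|\na u\|_2 .
\]
Integration over $I$ yields \eqref{imp}.
\end{proof}

For large $p$ and $T>1/p$, we measure the energy beyond the pressure level $p$ by
\begin{equation}\label{Ep}
\cE_p(T):=K_{p^{-1/2}}(T)+\int\Phi_p(\rho(T))\,dx+\int_{T-1/p}^Ta(u,u)\,dt .
\end{equation}
It is nonincreasing in $p$, and $\cE_p\le E_0$ a.e. by \eqref{basic}. For integers
$j$ we write $\Ga_j:=\Ga[e^j]$. The following lemma is the key step.

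\begin{lemma}\label{step}
There is a constant $h_0$ with the following property. Let $h\ge h_0$, let $R_0,R$
satisfy \eqref{block}, and let
\[
e^{-10h}\le\eta\le E_0,\qquad \theta:=\eta^{1/4}h^{-1/2}+h^{-5/4}.
\]
Let $P(R_0)\le p<p'\le P(R)$, let $J$ be the set of integers in
$[\log p+11h,\log p'-2h]$, and assume that
\begin{equation}\label{budget}
\sum_{j\in J}\frac1{\Ga_j}\ge\theta .
\end{equation}
If $\tau\ge1/p$ and $\cE_p\le\eta$ a.e. on $(\tau,T^*)$, then
$\cE_{p'}\le\eta/2$ a.e. on $(\tau+1/p,T^*)$.
\end{lemma}

\begin{proof}
All implicit constants are independent of $h$, and $h_0$ is taken large. In
particular $\theta\le1$. For $j\in J$ define
\begin{gather*}
r_j:=e^{-j/2},\qquad n_j:=\theta\Ga_j,\qquad t_j:=h^{1/4}r_j^2/n_j,\\
c_j^-:=e^{j+h/8},\qquad c_j:=e^{j+h/4}.
\end{gather*}
By \eqref{block} and \eqref{slow},
\begin{equation}\label{sizes}
e^{h/2}\le\Ga_j\le\Ga[c_j]\le2\Ga_j,\qquad h^{-5/4}e^{h/2}\le n_j\le e^h,\qquad
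t_j\le r_j^2\le1/p .
\end{equation}
Fix $T>\tau+1/p$ outside a null set, so that $\cE_p(T)\le\eta$ and the finitely
many inequalities \eqref{Fineq} with $(r,c)=(r_j,c_j)$ may be integrated up to $T$.

\emph{Step 1. Choice of a scale.} Put
\[
\mathcal B_j:=\int_{T-t_j}^T\Big(\frac{T-t}{t_j}\Big)^{1/2}a(u,u)\,dt,\qquad
\mathcal S_j:=\frac{c_j^-}{\Ga_j}\,\big|\{x:P(\rho(x,T))\ge c_j^-\}\big| .
\]
Since $t_{j+1}\le t_j/e$, the weights in the $\mathcal B_j$ have a bounded sum at
each time. Hence $\sum_{j\in J}\mathcal B_j\lesssim\eta$.

By \eqref{slow}, the numbers $c_j^-/\Ga_j$ increase at least by the factor $e/2$.
So at each point $x$, the sum of those with $c_j^-\le P(\rho(x,T))$ is bounded by a
constant times its last term. By \eqref{phi} and the monotonicity of $\Phi_p$, that
term is $O(\Phi_p(\rho(x,T)))$. Hence $\sum_{j\in J}\mathcal S_j\lesssim\eta$.

Condition \eqref{budget} says that $\sum_{j\in J}1/n_j\ge1$. Therefore some $j\in J$
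satisfies
\begin{equation}\label{good}
\mathcal B_j+\mathcal S_j\lesssim\eta/n_j .
\end{equation}
Fix this $j$ and write $r,n,c,c^-$ for $r_j,n_j,c_j,c_j^-$. Let $I:=[T-t_j,T]$ and
\[
m:=\eta\,\theta^{-2}h^{-7/4}.
\]
From $\theta^2\ge\eta^{1/2}h^{-1}$ and $h^{-5/4}\le\theta\le1$ we get
\begin{equation}\label{m}
e^{-11h}\le m\le\eta^{1/2}h^{-3/4},\qquad m\le\eta\,h^{3/4}.
\end{equation}
The Cauchy-Schwarz inequality and \eqref{good} give
\begin{equation}\label{sigma}
\sigma:=\int_I\|\na u\|_2\,dt\lesssim(t_j\mathcal B_j)^{1/2}
\lesssim r\sqrt m\,\frac h{\Ga_j}.
\end{equation}

\emph{Step 2. The pressure impulse.} Choose a smooth $\beta:[0,1]\to[0,1]$ with
$\beta=0$ where $P\le c^-$ and $\beta=1$ where $P\ge c$. Since $\log(c/c^-)=h/8$,
we can arrange that $|\rho\beta'|\le20\Ga_j/h$. Then Lemma \ref{impulse} applies
with $\kappa=41\Ga_j/h$, and $\kappa\sigma\lesssim r\sqrt m$ by \eqref{sigma}. At
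the final time, \eqref{good} gives
\[
\|\beta(\rho(T))\|_2^2\le\frac{\Ga_j\mathcal S_j}{c^-}
\lesssim\frac{\eta\,r^2e^{-h/8}}\theta\le mr^2 .
\]
By \eqref{betavar}, $f=\beta(\rho)^2$ satisfies $\sup_I\int f\,dx\le Cmr^2$, and
$Cm\le1$ by \eqref{m}. Put
\[
X:=\int_I\!\int(P-c)_+\,dxdt,
\]
which is finite by Definition \ref{def}. We use \eqref{imp} with $q=h$, so that
$m^{-1/q}\lesssim1$. Since $P\le c+(P-c)_+$ and
$\|\varphi_r*f\|_\infty\lesssim m$, we obtain
\[
X\le\int_I\!\int fP\,dxdt\lesssim\sqrt h\,mr^2+ct_j\,mr^2+mX .
\]
Here $ct_j=e^{h/4}h^{1/4}/n\le1$ by \eqref{sizes}, and $m\lesssim h^{-3/4}$ is
small. Thus
\begin{equation}\label{X}
X\lesssim\sqrt h\,mr^2 .
\end{equation}

\emph{Step 3. Little energy crosses the scale $r$ during $I$.} We have
$K_r\le\eta$ a.e. on $I$, because $r^2\le1/p$ and $I\subset(\tau,T^*)$. We integrate
the four terms on the right of \eqref{Fineq} over $I$. By \eqref{sizes} and
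\eqref{sigma}, the first two contribute at most
\[
\eta\,t_j/r^2+\eta\,\sigma/r\lesssim\eta\,e^{-h/4}.
\]
For the third term we use \eqref{phi} twice. Where $P\le4p$ we have
$P^2\lesssim p\Ga_j\Phi$. Where $P>4p$ we have $\min\{P,c\}\lesssim\Ga_j\Phi_p$.
Since $p\le ce^{-10h}\le c\eta$, it follows that
\[
\|\min\{P,c\}\|_2^2\lesssim p\Ga_j+c\Ga_j\eta\lesssim c\Ga_j\eta
\qquad\text{a.e. on }I .
\]
By \eqref{sigma}, \eqref{m} and $cr^2=e^{h/4}$, the third term contributes at most
\[
C(c\Ga_j\eta)^{1/2}\sigma\lesssim\big(e^{h/4}h^2\eta m/\Ga_j\big)^{1/2}
\lesssim\eta\,e^{-h/10}.
\]
By \eqref{X} and \eqref{m}, the fourth term contributes at most
\[
\eta^{1/2}r^{-2}X\lesssim(\eta h)^{1/2}m\le\eta\,h^{-1/4}.
\]

\emph{Step 4. Little energy is present at the start of $I$.} Let
$I_-:=[T-t_j,T-t_j/2]$. On $I_-$ the weight in $\mathcal B_j$ is at least
$1/\sqrt2$. So \eqref{K2} and \eqref{good} give
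\[
\frac1{t_j}\int_{I_-}K_r\,dt\lesssim\frac{r^2\mathcal B_j}{t_j}
\lesssim\eta\,h^{-1/4}.
\]
By \eqref{phi} and \eqref{X},
\[
\frac1{t_j}\int_{I_-}\!\int\Phi_c\,dxdt\lesssim\frac X{t_j\Ga_j}
\lesssim h^{1/4}m\theta=\frac\eta{\theta h^{3/2}}\le\eta\,h^{-1/4}.
\]
Hence $\cF(s)\lesssim\eta h^{-1/4}$ on a subset of $I_-$ of positive measure.
Integrating \eqref{Fineq} from such a time $s$ to $T$ and using Step 3, we arrive at
\[
K_r(T)+\int\Phi_c(\rho(T))\,dx+\int_{T-t_j/2}^Ta(u,u)\,dt\le C\eta\,h^{-1/4}.
\]
Since $p'\ge e^{j+2h}$, we have $r^2\ge1/p'$, $c\le p'$ and $t_j/2\ge1/p'$. The
left side is therefore at least $\cE_{p'}(T)$. The right side is at most $\eta/2$
for large $h_0$.
\end{proof}

\begin{proposition}\label{decay}
For each $\tau>0$ there is $p_0$, depending only on $\tau,M,E_0,\mu,\lambda$ and
$P$, such that for all $p\ge p_0$,
\begin{equation}\label{dec}
\cE_p(T)\le(\log p)^{-10}\qquad\text{for a.e. }T\in(\tau,T^*).
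\end{equation}
\end{proposition}

\begin{proof}
Let $R=P^{-1}(p)$ and $h=\log\Ga(R)$, and choose $R_0$ as in \eqref{block}. Then
$h\to\infty$ as $p\to\infty$. Put $\eta_k:=2^{-k}E_0$, and let $k_*\lesssim h$ be
the first index with $\eta_{k_*}\le e^{-10h}$. The numbers
$\theta_k:=\eta_k^{1/4}h^{-1/2}+h^{-5/4}$ satisfy
\[
\sum_{k<k_*}\big(\theta_k+14he^{-h/2}\big)\lesssim h^{-1/4}.
\]
For large $h$ this is less than $\log(R/R_0)$, by \eqref{slow}. We may therefore
choose densities $R_0<R_1<\dots<R_{k_*}\le R$ with
\[
\log(R_{k+1}/R_k)=\theta_k+14he^{-h/2}.
\]
Now $\log(R_{k+1}/R_k)=\int ds/\Ga[e^s]$, the integral being taken from
$\log P(R_k)$ to $\log P(R_{k+1})$. The integrand is at most $e^{-h/2}$, and it is
at most $1/\Ga_j$ on $[j,j+1]$. The intervals $[j,j+1]$ with $j\in J$ cover the
range of integration except for a set of length at most $13h+1$. Hence the pair
$P(R_k)<P(R_{k+1})$ satisfies \eqref{budget} with $\theta=\theta_k$.

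Start from $\cE_{P(R_0)}\le E_0$ and apply Lemma \ref{step} $k_*$ times. We find
\[
\cE_p(T)\le\cE_{P(R_{k_*})}(T)\le e^{-10h}=\Ga[p]^{-10}
\qquad\text{for a.e. }T>\frac{k_*+1}{P(R_0)} .
\]
By \eqref{log}, $\log P(R_0)\ge e^{h/6}$, so $(k_*+1)/P(R_0)<\tau$ for large $p$.
Finally, $\Ga[p]\ge\log p$ by \eqref{log}.
\end{proof}

\section{A Priori Estimates II: Bounds on the Pressure and the Velocity}

In this section constants may also depend on $\tau$. Each lemma holds for every
$\tau>0$, so we may use the preceding ones with $\tau/2$ in place of $\tau$.

\begin{lemma}\label{L1}
For a.e. $t\in(\tau,T^*)$ and all sufficiently small $\ell$,
\begin{equation}\label{xismall}
\|P\|_1\lesssim1,\qquad \|\xi_\ell\|_\infty\lesssim|\log\ell|^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
For large $p$, \eqref{phi}, \eqref{log} and \eqref{dec} give
\[
\int_{\{4p\le P\le4p^2\}}P\,dx\lesssim\Ga[4p^2]\int\Phi_p\,dx\lesssim(\log p)^{-7}.
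\]
Summing over $p=\exp(2^k)$ proves the first bound.

Let $B$ be a ball of small radius $s$, and let $V$ be the minimizer in \eqref{K}
for $W=u$ and $r=\sqrt s$. By \eqref{gn}, $\|V\|_8\lesssim s^{-1/2}$. Hence
\eqref{dec}, with $p=1/s$, gives
\[
\frac1s\int_B\rho|u|\,dx\lesssim\|\sqrt\rho\,(u-V)\|_2+s^{3/4}\|V\|_8
\lesssim|\log s|^{-5}.
\]
Since $|\xi_\ell|\le\chi_\ell*|\rho u|$, summing over $s=2^{-k}\ell$ proves the
second bound.
\end{proof}

\begin{lemma}\label{damp}
Let $p$ be large, and put $\ell:=p^{-1/4}$. There is a function $Z\ge0$ such that
\begin{equation}\label{Zlow}
Z\gtrsim(\log p)^{-3}\quad\text{a.e. on }\{P\ge2p,\ t>\tau\},
\end{equation}
and such that for all $4\le q<\infty$ and a.e. $T\in(\tau,T^*)$,
\begin{equation}\label{Zup}
\Big(\int\rho Z^q(T)\,dx\Big)^{1/q}\lesssim
p^{-1/4}+\sup_I\int_I\|F_\ell\|_q\,dt .
\end{equation}
The supremum is over the intervals $I\subset(\tau/2,T^*)$ of length at most $1/p$,
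and the constants are independent of $p$ and $q$.
\end{lemma}

\begin{proof}
Let $R=P^{-1}(p)\ge1/2$. By Lemma \ref{L1}, $|\xi_\ell|\le\varepsilon$ for
$t>\tau/2$, where $\varepsilon=C(\log p)^{-4}$. Define
\[
Z:=\big(\nu\log(\rho/R)+\xi_\ell-\varepsilon\big)_+ .
\]
Then $0\le Z\le\nu$, and $P\ge p$ wherever $Z>0$. Where $P\ge2p$, \eqref{log} gives
\[
Z\ge\frac{\nu\log2}{\Ga[2p]}-2\varepsilon\gtrsim(\log p)^{-3},
\]
which is \eqref{Zlow}.

The function $\rho Z^q$ is a $C^1$ function of
$(\rho,\xi_\ell)\in[0,1]\times[-\varepsilon,\varepsilon]$. We apply Lemma
\ref{chain} and use \eqref{Dxi} together with $\nu D\rho=-\rho(G+P)$. The terms
with $G$ cancel, and
\[
\frac d{dt}\int\rho Z^qdx=q\int\rho Z^{q-1}
\big(-P+\varphi_\ell*P-\nu\varphi_\ell*\dv u+F_\ell\big)dx .
\]
By \eqref{xismall}, $\varphi_\ell*P\le C\ell^{-2}\le p/2$. So on $\{Z>0\}$ we have
$-P+\varphi_\ell*P\le-p/2\le-pZ/(2\nu)$. Also
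$\|\varphi_\ell*\dv u\|_\infty\lesssim p^{1/4}\|\na u\|_2$. By H\"older's
inequality, $y:=(\int\rho Z^qdx)^{1/q}$ satisfies
\[
y'+\frac p{2\nu}\,y\le Cp^{1/4}\|\na u\|_2+\|F_\ell\|_q,\qquad y\le\nu .
\]
Integrate from $\tau/2$ to $T$, and cut the time integral into pieces of length
$1/p$. On each piece $\int\|\na u\|_2\,dt\lesssim p^{-1/2}$ by \eqref{basic}. The
exponential factors have a bounded sum, and \eqref{Zup} follows.
\end{proof}

\begin{lemma}\label{Lq}
For each $s<\infty$ there is a constant $C_s$ such that
$\|P\|_s+\|\rho P'(\rho)\|_s\le C_s$ for a.e. $t\in(\tau,T^*)$.
\end{lemma}

\begin{proof}
Take $q=(\log p)^2$ in Lemma \ref{damp}. By \eqref{F2} and \eqref{dec}, the right
side of \eqref{Zup} is at most
\[
C\big(p^{-1/4}+q^2p^{-1}+q^2(\log p)^{-10}\big)\lesssim(\log p)^{-6}.
\]
Chebyshev's inequality and \eqref{Zlow} then give, for all large $p$,
\[
|\{P\ge2p\}|\le2\big(C(\log p)^{-3}\big)^q\le\exp\big(-(\log p)^2\big).
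\]
This bounds $P$ in every $L^s$. By \eqref{log}, $\rho P'=\Ga P\lesssim1+P^2$.
\end{proof}

\begin{lemma}\label{H1}
For a.e. $t\in(\tau,T^*)$,
\begin{equation}\label{H1b}
\|u(t)\|_{H^1}+\int_t^{\min\{t+1,T^*\}}
\big(\|\na G\|_2^2+\|\na\omega\|_2^2+\|\na u\|_4^4\big)ds\lesssim1 .
\end{equation}
Moreover, the energy equality holds on $(\tau,T^*)$.
\end{lemma}

\begin{proof}
We work on $(\tau/2,T^*)$, where Lemma \ref{Lq} holds. Let $\bar P$ be the mean of
$P$, and set
\[
z:=\nu^{-1}\na\Delta^{-1}(P-\bar P),\qquad W:=u-z,\qquad g:=-(z_t+u\cdot\na z).
\]
Then $Lz=\na P$, $\curl W=\omega$ and $\nu\dv W=G+\bar P$. Also $z$ is bounded in
$W^{1,s}$ for every $s<\infty$. By \eqref{ren}, truncation and Lemma \ref{Lq},
\[
P_t+\dv(Pu)=(P-\rho P')\dv u .
\]
Therefore
\[
\|g\|_2\lesssim\|Pu\|_2+\|(P-\rho P')\dv u\|_{3/2}+\|u\|_4\|\na z\|_4
\lesssim1+\|\na u\|_2 ,
\]
and $W$ solves \eqref{Weq}.

Letting $c\to\infty$ in \eqref{lowpot} gives
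$\frac d{dt}\int\Phi\,dx=-\int P\dv u\,dx=-a(u,z)$. Testing the momentum equation
with $z$ and the mass equation with $|z|^2/2$ gives
\[
\frac d{dt}\int\rho u\cdot z\,dx=-a(W,z)-\int\rho u\cdot g\,dx,\qquad
\frac d{dt}\int\frac{\rho|z|^2}2dx=-\int\rho z\cdot g\,dx .
\]
Combining these three identities, we find
\begin{equation}\label{EW}
\frac d{dt}\int\frac{\rho|W|^2}2dx+a(W,W)-\int\rho g\cdot W\,dx
=\frac{dE}{dt}+a(u,u)\le0 .
\end{equation}

Let $V_r$ be the minimizer in \eqref{K} for this $W$, and put
\[
Y:=r^{-2}K_r[W],\qquad Q:=r^{-2}\|\sqrt\rho\,(W-V_r)\|_2 .
\]
By \eqref{EL}, $\|\na^2V_r\|_2\lesssim Q$ and
$a(W,W-V_r)=a(W-V_r,W-V_r)+r^2Q^2$. Subtract \eqref{low1} from \eqref{EW} and
divide by $r^2$. With \eqref{K1} and \eqref{K3} we get
\[
Y'+Q^2+r^{-2}a(W-V_r,W-V_r)\le\|g\|_2Q+C\|\na u\|_2Y^{1/2}Q .
\]
Hence
\[
Y'+\frac12Q^2+r^{-2}a(W-V_r,W-V_r)\le C(1+\|\na u\|_2^2)(1+Y).
\]
By \eqref{K2}, $Y\lesssim1+\|\na u\|_2^2$. So every time interval of length
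$\min\{1,\tau/2\}$ contains a set of positive measure on which $Y\lesssim1$.
Gr\"onwall's inequality and \eqref{basic} now show that, for a.e. $t>\tau$ and
uniformly in $r$,
\[
\|\na V_r(t)\|_2^2+\int_t^{\min\{t+1,T^*\}}
\big(\|\na^2V_r\|_2^2+r^{-2}\|W-V_r\|_{H^1}^2\big)ds\lesssim1 .
\]
Letting $r\to0$, we bound $W$ in $L^\infty_tH^1_x\cap L^2_tH^2_x$ on unit time
intervals. This gives \eqref{H1b}, by \eqref{gn} and the bounds on $z$.

Finally, $V_r\to W$ in $L^2_tH^1_x$ and $K_r[W]\to0$. By \eqref{K3}, also
$\cR_r\to0$ in $L^1_t$. Passing to the limit in \eqref{low1} shows that the left
side of \eqref{EW} vanishes. This is the energy equality.
\end{proof}

\begin{lemma}\label{Linf}
For a.e. $t\in(\tau,T^*)$ we have $\|P\|_\infty\lesssim1$.
\end{lemma}

\begin{proof}
By \eqref{F2} and \eqref{H1b}, $\int_I\|F_\ell\|_\infty\,dt\lesssim p^{-3/4}$ for
the intervals $I$ in Lemma \ref{damp}. Letting $q\to\infty$ in \eqref{Zup}, we get
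$Z\lesssim p^{-1/4}$ a.e. on $\{\rho>0,\ t>\tau\}$. If $p$ is a sufficiently large
constant, this is compatible with \eqref{Zlow} only if $\{P\ge2p,\ t>\tau\}$ is a
null set.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

\begin{proof}[Proof of Theorem \ref{th1}]
The bound \eqref{reg} is given by Lemmas \ref{H1} and \ref{Linf}. None of the
constants in Sections 2--4 depends on $T^*$. The energy equality holds on
$(\tau,T^*)$ for every $\tau>0$, and hence on $(0,T^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
\emph{Step 1. Smooth data.} Let the data be smooth, with $0<\rho_0<1$. The
classical local theory \cite{N} gives a smooth solution on a maximal interval
$[0,T^*)$. It is also a finite energy weak solution. Suppose that $T^*<\infty$. By
Theorem \ref{th1}, $\rho$ stays away from $1$, and $u\in L^\infty(0,T^*;H^1)$ and
$\na u\in L^4(0,T^*;L^4)$.

The continuation argument is now standard; see \cite{H,SZ} and
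\cite[Section 4]{LX}. We recall it, with constants that depend on the solution. Put
$\dot u=u_t+u\cdot\na u$. Applying $\partial_t+\dv(u\,\cdot)$ to the momentum
equation and testing with $\dot u$ gives
\[
\frac d{dt}\|\sqrt\rho\,\dot u\|_2^2+a(\dot u,\dot u)\le C(1+\|\na u\|_4^4).
\]
Thus $\dot u\in L^2_tH^1_x$. From $\rho\dot u=\na G+\mu\na^\bot\omega$ we get
$\dv u,\ \omega\in L^2_tL^\infty_x$, so $\rho$ stays away from $0$. Moreover,
\begin{gather*}
\frac d{dt}\|\na\rho\|_4\le C(1+\|\na u\|_\infty)\|\na\rho\|_4+C\|\dot u\|_4,\\
\|\na u\|_\infty\le C(1+\|\dv u\|_\infty+\|\omega\|_\infty)
\log\big(e+\|\dot u\|_4+\|\na\rho\|_4\big),
\end{gather*}
where the second line is the Beale-Kato-Majda inequality. Gr\"onwall's inequality
yields $\na\rho\in L^\infty_tL^4_x$ and $\na u\in L^1_tL^\infty_x$. All higher
Sobolev norms then stay bounded up to $T^*$, which contradicts maximality. So
$T^*=\infty$.

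\emph{Step 2. Approximation.} For general data let $M=\int\rho_0\,dx\in(0,1)$, and
set
\[
\rho_0^\delta:=(1-\delta)\varphi_\delta*\rho_0+\delta M,\qquad
m_0^\delta:=(1-\delta)\varphi_\delta*m_0 .
\]
These data are smooth, $0<\rho_0^\delta<1$, and their mass is $M$. Their energies
are bounded, by convexity. Let $(\rho^\delta,u^\delta)$ be the solutions from Step
1. They satisfy \eqref{basic} and \eqref{reg} uniformly in $\delta$.

We claim that no pressure concentrates at $t=0$, that is,
\begin{equation}\label{noconc}
\lim_{\tau\to0}\ \sup_\delta\int_0^\tau\!\int P(\rho^\delta)\,dxdt=0 .
\end{equation}
Let $m>0$ be small. Since $\Phi\to\infty$, there is $R<1$ such that
$|\{\rho^\delta(t)\ge R\}|\le m/16$ for all $t$ and $\delta$. Choose $\beta$ with
$\beta=0$ on $[0,R]$ and $\beta=1$ on $[(1+R)/2,1]$. Apply \eqref{imp} with $r=1/4$
and $q=4$, and note that $\sigma\lesssim\sqrt\tau$. This gives
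\[
\int_0^\tau\!\int P(\rho^\delta)\,dxdt\le\tau P\Big(\frac{1+R}2\Big)+Cm^{3/4}
+C\kappa\sqrt\tau+Cm\int_0^\tau\!\int P(\rho^\delta)\,dxdt .
\]
We absorb the last term, let $\tau\to0$, and then let $m\to0$. This proves
\eqref{noconc}.

\emph{Step 3. Passage to the limit.} We follow \cite{L2}, and denote weak limits
by an overline. Along a subsequence, $u^\delta\rightharpoonup u$ in
$L^2_{\rm loc}([0,\infty);H^1)$. By the equations, $\rho^\delta$,
$\rho^\delta\log\rho^\delta$ and $\rho^\delta u^\delta$ converge in $H^{-1}$,
locally uniformly in $t>0$. Write $\rho$ for the limit of $\rho^\delta$. Then the
limits of $\rho^\delta u^\delta$ and $\rho^\delta u^\delta\otimes u^\delta$ are
$\rho u$ and $\rho u\otimes u$.

By \eqref{reg}, the fluxes $G^\delta$ are bounded in $L^2_{\rm loc}(0,\infty;H^1)$.
Hence $\overline{\rho G}=\rho\,\overline G$. Since $P$ is increasing,
\[
\nu\big(\overline{\rho\dv u}-\rho\dv u\big)=\overline{\rho P}-\rho\overline P\ge0 .
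\]
Renormalizing the mass equation, we see that the nonnegative quantity
$\int(\overline{\rho\log\rho}-\rho\log\rho)\,dx$ is nonincreasing for $t>0$. It is
also $O(\sqrt t)$, because $\rho_0^\delta\to\rho_0$ strongly and the divergences
are bounded in $L^2_{t,x}$. So it vanishes, and $\rho^\delta\to\rho$ strongly.

By \eqref{reg}, $P(\rho^\delta)\to P(\rho)$ and $\Phi(\rho^\delta)\to\Phi(\rho)$
in $L^1_{\rm loc}(0,\infty;L^1)$. Thus $(\rho,u)$ solves \eqref{ns}, and \eqref{ei}
follows by lower semicontinuity. By \eqref{basic} and \eqref{noconc}, the pairs
$(\rho^\delta,\rho^\delta u^\delta)$ are equicontinuous at $t=0$ with values in
$\mathcal D'(\T^2)$, so the initial data are attained. Theorem \ref{th1} then gives
\eqref{reg}.
\end{proof}

\end{document}
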